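\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{assumption}[lemma]{Assumption}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\R}{{\mathbb R}}
\newcommand{\e}{\varepsilon}
\newcommand{\OO}{\mathcal O}

\begin{document}

\title[Global control without geometric control]{Small-Time Global
Controllability of the Cubic Schr\"odinger Equation without Geometric
Control}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the cubic Schr\"odinger equation on the two-sphere can be
steered exactly from any smooth state to any other one, in any positive
time, by a control supported in any nonempty open set. The same holds on
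every closed surface covered by simple geodesic arcs ending in the
control region. The phenomenon is nonlinear: for small control regions
on the sphere, the linear equation is not exactly controllable in any
time.
\end{abstract}
\maketitle

\section{Introduction and main result}

This paper is concerned with the control system
\begin{equation}\label{nls}
\left\{
\begin{aligned}
i\partial_tu+\Delta u&=\nu|u|^2u+f,\\
u\big|_{t=0}&=u_0,
\end{aligned}
\right.
\end{equation}
on a smooth, compact, connected Riemannian surface $M$ without boundary.
Both signs $\nu=\pm1$ are allowed. A nonempty open set $\omega\subset M$
is given, and a \emph{control} of duration $T$ is a function
$f\in C_c^\infty((0,T)\times\omega)$. The problem is to choose $f$ so
that $u(T)$ equals a prescribed state.

For the linear equation, Lebeau \cite{Le} proved exact controllability
in any time under the \emph{geometric control condition}, which asks
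that every geodesic meet $\omega$. On flat tori \cite{Ja} and on
negatively curved surfaces \cite{DJN}, any $\omega$ will do. On the
sphere, by contrast, controllability is lost as soon as one great circle
avoids $\overline\omega$; see the survey \cite{LaS} and
Remark~\ref{rem:lin}.

Large data for \eqref{nls} were treated by Dehman, G\'erard and Lebeau
\cite{DGL} in the defocusing case, and by Laurent \cite{La} on some
three-dimensional manifolds. They assume geometric control and a unique
continuation property; Loyola \cite{Lo} has since derived unique
continuation from geometric control. The solution is first damped until
it is small, and is then controlled by perturbing the linear theory.
This method has two limitations. First, the control time grows with the
data (at most logarithmically in \cite{LM}). The recent preprint
\cite{circle} removes this dependence on the circle. Second, the linear
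equation has to be controllable. In fact, on $S^3$ exponential
stabilization by damping fails when a geodesic avoids the support of the
damping \cite[Proposition~9.1]{La}.

We show that neither limitation is inherent in \eqref{nls}. Call
\emph{chord} an injective geodesic segment whose two endpoints lie in
$\omega$. Instead of a condition on all geodesics, we need one geodesic
through each point.

\begin{assumption}\label{ass}
Every point of $M$ is an interior point of a chord.
\end{assumption}

\begin{theorem}\label{theo}
Let Assumption~\ref{ass} hold and let $\nu=\pm1$. For all $T>0$ and all
$u_0,u_1\in C^\infty(M)$, there exists
$f\in C_c^\infty((0,T)\times\omega)$ such that \eqref{nls} has a
solution $u\in C^\infty([0,T]\times M)$ with $u(T)=u_1$.

In particular, this is true on the round sphere $S^2$ for every nonempty
open set $\omega$.
\end{theorem}

For the last statement, take a great circle through the given point and
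through another point in $\omega$, and delete a short arc around the
latter. More examples are listed in Section~\ref{sec:disc}. We know of
no earlier large-data exact controllability theorem for \eqref{nls}, in
any time, in a geometry where the linear equation is not exactly
controllable.

\begin{remark}\label{rem:lin}
Theorem~\ref{theo} is false for $\nu=0$. Let $\omega\subset S^2$ be a
small polar cap. The normalized harmonics $e_n=c_n(x_1+ix_2)^n$ are
$O(e^{-cn})$ on $\omega$. By Duhamel's formula, a datum which can be
steered to zero satisfies $\langle u_0,e_n\rangle=O(e^{-cn})$, and
smooth functions need not do so.
\end{remark}

The proof uses two effects of weakly nonlinear geometric optics. A
high-frequency beam traveling along chords acts on the rest of the
solution as a real potential (\emph{cross-phase modulation}). With such
potentials we carry the solution into $\omega$, piece by piece, and
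erase it there. What is left is small, and we cancel it exactly by
\emph{four-wave mixing}, which creates waves in directions that cannot
be reached from $\omega$.

Several ingredients come from earlier work. The use of the nonlinearity
to gain missing directions goes back to Coron's return method \cite{Co}
and to Agrachev and Sarychev \cite{AS}. The passage from phase
multiplications to gradient flows is due, for bilinear controls, to
Beauchard and Pozzoli \cite{BP}; see \cite{BCP} for a nonlinear WKB
version. We compensate polynomial losses in stability estimates by
expansions of high order, as in \cite{CMS}. The rectangle rule for cubic
resonances is that of \cite{CDS}, and the creation of new waves by
interaction is familiar from inverse problems \cite{KLU}.

In Section~\ref{sec:exp} we construct approximate solutions containing a
beam, and in Section~\ref{sec:stab} we justify them.
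Section~\ref{sec:trans} yields approximate null controllability for
large data, and Section~\ref{sec:small} exact null controllability for
small data. Theorem~\ref{theo} is deduced and discussed in
Section~\ref{sec:disc}. One computation is deferred to
Appendix~\ref{sec:app}.

\medskip\noindent\textbf{Notation.}
We set $P=i\partial_t+\Delta$ and $F(u)=\nu|u|^2u$, and identify vectors
with covectors. For integers $m\ge2$, \eqref{nls} is locally well posed
in the algebra $H^m(M)$, and
\begin{equation}\label{tame}
\|u(t)\|_{H^m}\le\Big(\|u_0\|_{H^m}+\int_0^t\|f\|_{H^m}\Big)
\exp\Big(C_m\int_0^t\|u\|_{L^\infty}^2\Big).
\end{equation}

We use the standard semiclassical calculus \cite{Zw}, with parameter
$h$. A family of functions is \emph{negligible} if all its derivatives
are $O(h^\infty)$. A polynomially bounded family $v$ is \emph{localized}
in a compact subset $\Gamma$ of phase space if $v-Av$ is negligible for
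every compactly microlocalized $A$ which is the identity near $\Gamma$.
A product is localized in the fiberwise sum of the sets attached to its
factors, and conjugation changes the sign of covectors. The group
$e^{ish\Delta}$ moves $\Gamma$ by the Hamiltonian flow of $|\xi|^2$.

In a construction with finitely many steps, ``localized \emph{near}
$\Gamma$'' refers to a neighborhood of $\Gamma$ which can be made as
small as we wish by shrinking the supports chosen at the start. How much
they must be shrunk depends only on the geometry and on the number of
steps.

\section{Asymptotic expansion: the effective potential}\label{sec:exp}

Fix a unit speed chord $\gamma_{z_0}:[0,\ell]\to M$ and an interior
point $\gamma_{z_0}(s_0)$. Let $\Sigma$ be a small disc in the unit
tangent bundle, centered at the initial vector $z_0$ and transversal to
the geodesic flow. The geodesics $\gamma_z:[0,\ell]\to M$,
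$z\in\Sigma$, are chords, and $(z,s)\mapsto(\gamma_z(s),\gamma_z'(s))$
is a diffeomorphism onto its image. Choose a real
$\chi\in C_c^\infty(0,\ell)$ with $\chi(s_0)=1$, such that
$\gamma_z(\supp\chi')$ stays in a compact subset of $\omega$. For
$a\in C_c^\infty(\Sigma)$, define $W[a]$ by
\begin{equation}\label{W}
\int_MW[a]\,\Psi\,dx=\int_\Sigma\int_0^\ell
a(z)\chi(s)^2\Psi(\gamma_z(s))\,ds\,dz,\qquad\Psi\in C(M).
\end{equation}
This function is smooth, being the fiber integral of a smooth density on
the unit tangent bundle. In this section and the next one,
$h=1/\lambda$.

A WKB wave traveling along these chords may run into caustics. We
therefore use a superposition with random phases, whose supremum is only
logarithmically large, as for the random waves of \cite{BL}.

\begin{lemma}\label{lem:beam}
There is $C_0$ with the following property. Let
$a\in C_c^\infty(\Sigma)$, $0\le a\le1$. For large $\lambda$ there
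exists $Z$, localized in
$\{(\gamma_z(s),\gamma_z'(s)):z\in\supp a,\ 0\le s\le\ell\}$, such that
$(\Delta+\lambda^2)Z$ is negligible outside a compact subset of
$\omega$, and
\begin{equation}\label{Z}
\|Z\|_{L^\infty}\le C_0\sqrt{\log\lambda},\qquad
\big\||Z|^2-W[a]\big\|_{H^{-1/2}}\le\lambda^{-1/13}.
\end{equation}
\end{lemma}

\begin{proof}
In Fermi coordinates $(s,y)$ along $\gamma_z$, the Gaussian beam
construction \cite{Ra} gives, uniformly in $z$, functions
\[
G_z=\lambda^{1/4}\chi(s)\,b(s,y;\lambda)\,
e^{i\lambda(s+H(s)y^2/2+O(y^3))},\qquad\im H>0,
\]
with $|b(s,0;\lambda)|^2=(\im H(s)/\pi)^{1/2}+O(\lambda^{-1})$. They are
localized on the lift of $\gamma_z$, and $(\Delta+\lambda^2)G_z$ is
negligible except near $\gamma_z(\supp\chi')$. Moreover
$|G_z|\lesssim\lambda^{1/4}e^{-c\lambda y^2}$, and
\begin{equation}\label{G}
\int_M\Psi|G_z|^2dx=\int_0^\ell\chi^2\,\Psi\circ\gamma_z\,ds
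+O(\lambda^{-1/2}\|\Psi\|_{C^1}).
\end{equation}
In the same coordinates, $\gamma_{z'}$ is a graph $y=d(s)$ with
$|d|+|d'|\simeq|z-z'|$ and $|d''|\lesssim|z-z'|$. Hence
\begin{equation}\label{overlap}
\int_M|G_z||G_{z'}|\,dx\lesssim\int e^{-c\lambda d(s)^2}ds
\lesssim\min\big(1,\lambda^{-1/2}|z-z'|^{-1}\big).
\end{equation}

Let $(z_j)$ be a square grid of mesh $1/\lambda$ in $\Sigma$, and set
\[
Z=\lambda^{-1}\sum_ja(z_j)^{1/2}e^{i\vartheta_j}G_{z_j},
\]
with independent uniform angles $\vartheta_j$. There are $O(\lambda^2)$
terms, so the localization and the equation hold for all choices of the
angles.

The signed distance from a fixed point $x$ to $\gamma_z$ has a
nonvanishing differential in $z$. Therefore
$\lambda^{-2}\sum_j|G_{z_j}(x)|^2\le C$. Since
$|\nabla Z|\lesssim\lambda^3$, Hoeffding's inequality on a
$\lambda^{-4}$-net of $M$ gives the first bound in \eqref{Z} with
probability tending to one, and with $C_0$ independent of $a$.

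By \eqref{G}, $\mathbb E|Z|^2-W[a]=O(\lambda^{-1/2})$ in $H^{-3}$. By
\eqref{overlap}, for real $\Psi$,
\[
\operatorname{Var}\int_M\Psi|Z|^2
\le\lambda^{-4}\sum_{j\ne l}\Big|\int_M\Psi G_{z_j}\overline{G_{z_l}}\Big|^2
\lesssim\frac{\log\lambda}{\lambda}\|\Psi\|_{L^\infty}^2 .
\]
We sum this over an orthonormal basis of eigenfunctions, using
H\"ormander's bound \cite{Ho}
\begin{equation}\label{hor}
\big\|\mathbf 1_{[\mu,\mu+1]}(\sqrt{-\Delta})\big\|_{L^2\to L^\infty}
\lesssim(1+\mu)^{1/2}.
\end{equation}
It follows that
$\mathbb E\||Z|^2-W[a]\|_{H^{-3}}^2\lesssim\lambda^{-1}\log\lambda$.
Markov's inequality and interpolation with $L^2$ give the second bound
in \eqref{Z} for a suitable choice of the angles.
\end{proof}

Let $c\in C_c^\infty(0,\tau)$ be real and $W=W[a]$. If we insert
$v+c(t)Ze^{-i\lambda^2t}$ into \eqref{nls}, keep the terms that do not
oscillate in time, and replace $|Z|^2$ by $W$, we find
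\begin{equation}\label{eff}
Pv=F(v)+2\nu c(t)^2Wv.
\end{equation}
This ansatz can be corrected to any order.

\begin{proposition}\label{prop:DA}
Let $k\ge2$, $r\ge k+2$ and $z_*\in\Sigma$. There is a neighborhood
$\Sigma'$ of $z_*$ with the following property. Let
$a\in C_c^\infty(\Sigma')$, $0\le a\le1$, and let $v$ be a smooth
solution of \eqref{eff} on $[0,\tau]$. Then there are controls
$f^\lambda$ and functions
$u^\lambda=v+cZe^{-i\lambda^2t}+\mathtt w$ such that
\[
Pu^\lambda-F(u^\lambda)=f^\lambda+R,\qquad\mathtt w(0)=0,\qquad
\|\mathtt w(\tau)\|_{H^k}\to0\quad(\lambda\to\infty),
\]
and, uniformly on $[0,\tau]$ and for every $m\ge0$,
\[
\|\mathtt w\|_{L^\infty}\lesssim\lambda^{-1/13},\qquad
\|R\|_{L^2}\lesssim\lambda^{1-r},\qquad
\|u^\lambda\|_{H^m}+\|f^\lambda\|_{H^m}\lesssim\lambda^{m+3}.
\]
\end{proposition}

\begin{proof}
Write $\gamma=\gamma_{z_*}$. Let $\Gamma_0$ be the zero section, and
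$\Gamma_n=\{(\gamma(s),n\gamma'(s))\}$ for $n\ne0$. Because $\gamma$ is
injective, the fiberwise sum of $\Gamma_n$ and $\Gamma_{n'}$ lies in
$\Gamma_{n+n'}$.

A finite sum $\sum_nR_n(t,x)e^{-in\lambda^2t}$ is called \emph{adapted}
if each $R_n$ is localized near $\Gamma_n$ with all its time
derivatives, vanishes near $t=0$, and vanishes for $t\notin\supp c$ when
$n\ne0$. Adapted sums are stable under products, conjugation, and
multiplication by $v$ or $\overline v$. In this proof, every estimate on
a coefficient is meant to hold for all its time derivatives as well. An
adapted residual has \emph{order} $\rho$ if
\[
\|R_0\|_{H^{-1/2}}\lesssim\lambda^{-\rho},\qquad
\|R_n\|_{L^2}\lesssim\lambda^{1/4-\rho}\quad(n\ne0).
\]

For $\mathtt w=0$ the residual has order $1/13$, up to a control and a
negligible term. This follows from Lemma~\ref{lem:beam}, since
$R_0=-2\nu c^2(|Z|^2-W)v$. Suppose that an adapted $\mathtt w$, with
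coefficients $O(\lambda^{-1/13})$ in $L^\infty$, gives a residual of
order $\rho\ge1/13$. We add to it an adapted corrector
$\sum w_ne^{-in\lambda^2t}$ with
\begin{equation}\label{corr}
\|w_0\|_{H^{3/2}}\lesssim\lambda^{-\rho},\qquad
\lambda^{1/2}\|w_n\|_{L^2}+\|w_n\|_{L^\infty}\lesssim\lambda^{-\rho-1/4}
\quad(n\ne0).
\end{equation}

\emph{The harmonics $n\ne0,1$.} On $\Gamma_n$ we have
$n-|\xi|^2=n-n^2\ne0$. An elliptic parametrix solves
$(\Delta+n\lambda^2)w_n=-R_n$ up to a negligible term, with a gain of
$\lambda^{-2}$ in $L^2$. Bernstein's inequality gives \eqref{corr}.

\emph{The harmonic $n=1$.} By a microlocal partition of unity, we may
suppose $R_1$ localized near a single point
$(\gamma(s_1),\gamma'(s_1))$. The group
$V(s)=e^{is(\Delta+\lambda^2)/(2\lambda)}$ moves this point along
$\gamma$ at unit speed. Take $\theta\in C_c^\infty([0,\infty))$ with
$\theta(0)=1$ and with $\theta'$ supported close to $\ell-s_1$. Then
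\[
w_1=\frac i{2\lambda}\int_0^\infty\theta(s)V(s)R_1\,ds
\quad\text{satisfies}\quad
(\Delta+\lambda^2)w_1=-R_1-\int_0^\infty\theta'(s)V(s)R_1\,ds .
\]
The last integral is localized over a neighborhood of
$\gamma(\ell)\in\omega$, so it is a control plus a negligible term. The
function $w_1$ is localized near $\Gamma_1$, and
$\|w_1\|_{L^2}\lesssim\lambda^{-1}\|R_1\|_{L^2}$. From \eqref{hor} and
the Cauchy--Schwarz inequality,
\[
\|w_1\|_{L^\infty}\lesssim\lambda^{1/2}\big(\|w_1\|_{L^2}
+\lambda^{-1}\|(\Delta+\lambda^2)w_1\|_{L^2}\big),
\]
and \eqref{corr} follows. The solution operators used so far do not
depend on $t$, so they preserve supports in time.

\emph{The harmonic $n=0$.} We solve
\begin{equation}\label{mean}
Pw_0-\nu\big(2|v|^2w_0+v^2\overline w_0+2c^2Ww_0\big)=-R_0,
\qquad w_0(0)=0.
\end{equation}
The coefficients are smooth and independent of $\lambda$, and $R_0$
vanishes near $t=0$. Hence all time derivatives of $w_0$ are
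$O(\lambda^{-\rho})$ in $H^{-1/2}$, and polynomially bounded in every
$H^m$. Now regard \eqref{mean} as a formula for $\Delta w_0$. It gives
the $H^{3/2}$ bound. It also shows that on frequencies
$\ge\delta\lambda$, where $R_0$ is negligible, any bound valid for all
time derivatives of $w_0$ improves by a factor $\lambda^{-2}$, after an
arbitrarily small increase of $\delta$. By iteration, $w_0$ is localized
near $\Gamma_0$.

\emph{The new residual.} Up to controls and negligible terms, it
consists of the following.
\begin{itemize}
\item Terms containing some $w_n$ or $\partial_tw_n$ with $n\ne0$. They
are $O(\lambda^{-\rho-3/4}\log\lambda)$ in $L^2$.
\item Terms containing $w_0$ and a second factor from $\mathtt w$ or
$w_0$. They are $O(\lambda^{-\rho-1/13}\log\lambda)$ in $L^2$.
\item Terms linear in $w_0$, with two factors from
$v+cZe^{-i\lambda^2t}$, which belong to a harmonic $n\ne0$. They are
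$O(\lambda^{-\rho}\log\lambda)$ in $L^2$.
\item The term $-2\nu c^2(|Z|^2-W)w_0$. It is
$O(\lambda^{-\rho-1/13})$ in $H^{-1/2}$, since functions in $H^{3/2}$
are multipliers of $H^{-1/2}$.
\end{itemize}
So the new residual has order $\rho+1/20$. After finitely many steps it
has order $r$, and the number of steps determines $\Sigma'$. All
coefficients are localized at frequencies $O(\lambda)$, which gives the
stated bounds on $R$, $u^\lambda$ and $f^\lambda$.

Near $t=\tau$ only the harmonic $n=0$ is present, and
\[
\Delta\mathtt w=-i\partial_t\mathtt w+F(v+\mathtt w)-F(v)+R_0 .
\]
There, with all time derivatives, $\mathtt w=O(\lambda^{-1/13})$ in the
algebra $H^{3/2}$ and $R_0=O(\lambda^{k+1-r})$ in $H^k$. Repeated
elliptic regularity yields $\mathtt w(\tau)=O(\lambda^{-1/13})$ in
$H^k$.
\end{proof}

\section{Nonlinear stability and control of the phase}\label{sec:stab}

Fix an integer $k\ge2$. A smooth state $u'$ is \emph{attainable from $u$
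in time $t\ge0$} if, for every $\eta>0$, some control of duration at
most $t+\eta$ leads from $u$ to within $\eta$ of $u'$ in $H^k$. By
continuous dependence on the data in $H^k$, this relation is transitive,
and the times add up.

\begin{proposition}\label{prop:kick}
The following states are attainable from $u_0\in C^\infty(M)$ in time
$0$:
\begin{itemize}
\item[(i)] $e^{-i\nu W[a]}u_0$, for every $a\in C_c^\infty(\Sigma)$ with
$a\ge0$;
\item[(ii)] $(1-\varrho)u_0$, for every $\varrho\in C_c^\infty(\omega)$.
\end{itemize}
\end{proposition}

\begin{proof}
Take a real $c_1\in C_c^\infty(0,1)$ with $2\int c_1^2=1$, and let
$c(t)=\tau^{-1/2}c_1(t/\tau)$. For (ii), use the control
$-2ic^2\varrho u_0$ and let $\tau\to0$ in Duhamel's formula.

We prove (i). We will choose $r$ below, depending only on $M$, $k$ and
$C_0$. Write $a$ as a finite sum of functions with values in $[0,1]$,
each supported in one of the corresponding neighborhoods $\Sigma'$ of
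Proposition~\ref{prop:DA}. By transitivity, it suffices to treat one
summand.

In the time variable $t/\tau$, equation \eqref{eff} reads
$i\partial v=2\nu c_1^2Wv+\tau(F(v)-\Delta v)$. By energy estimates, the
solution with datum $u_0$ exists on $[0,\tau]$ for small $\tau$, and
$v(\tau)\to e^{-i\nu W}u_0$ in $C^\infty$ as $\tau\to0$. Fix a small
$\tau$. Let $u$ solve \eqref{nls} with the control $f^\lambda$, and set
$\mathtt e=u-u^\lambda$.

As long as $\|\mathtt e\|_{L^\infty}\le1$, \eqref{Z} gives
\[
\int_0^t\big(\|u\|_{L^\infty}^2+\|u^\lambda\|_{L^\infty}^2\big)
\le2C_0^2\log\lambda+O(1).
\]
The $L^2$ energy estimate for $\mathtt e$, and \eqref{tame} for $u$,
then imply
\[
\|\mathtt e\|_{L^2}\lesssim\lambda^{C_1-r},\qquad
\|\mathtt e\|_{H^{k+1}}\lesssim\lambda^{C_1},
\]
where $C_1\ge1$ depends only on $M$, $k$ and $C_0$. Take
$r=(k+1)(C_1+1)$. By interpolation,
$\|\mathtt e\|_{H^k}\lesssim\lambda^{-1}$. For large $\lambda$, a
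continuity argument shows that $u$ exists and obeys this bound on
$[0,\tau]$. Thus $u(\tau)\to v(\tau)$ in $H^k$.
\end{proof}

\section{Transport of the support}\label{sec:trans}

The potentials $W[a]$ have a sign, so we cannot expect to undo a phase
multiplication. We therefore let the phase grow, and keep track only of
the region that carries the solution.

Let $\mu\to\infty$ be a new parameter. For a compact set $K\subset M$,
denote by $\mathcal W(K)$ the set of families $b_\mu e^{i\mu S}$, where
$S$ is smooth and real, and $b_\mu$ is bounded in $C^\infty(M)$ and is
$O(\mu^{-\infty})$ in $C^\infty_{\rm loc}(M\setminus K)$. Write
$K\rightsquigarrow K'$ if from each family in $\mathcal W(K)$ some
family in $\mathcal W(K')$ is attainable in time $O(1/\mu)$.

Let $\mathcal S$ be the set of continuous maps $X:M\to M$ such that
$K\rightsquigarrow K'$ for every compact $K$ and every compact
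neighborhood $K'$ of $X(K)$. This set is closed under composition and
under uniform limits.

\begin{lemma}\label{lem:grad}
Let $t\mapsto a_t\ge0$ be a smooth path in $C_c^\infty(\Sigma)$. The
flow of $\dot x=-\nu\nabla W[a_t](x)$, from time $0$ to any positive
time, belongs to $\mathcal S$.
\end{lemma}

\begin{proof}
Start from $b_\mu e^{i\mu S}\in\mathcal W(K)$, and let $W=W[a]$ with
$a\ge0$. By Proposition~\ref{prop:kick}, we may replace $S$ by
$S_0=S-\nu LW$, for any constant $L>0$. Then let the equation evolve
without control. In the time variable $s=\mu t$, the solution is
$be^{i\mu\phi}$, where
\begin{equation}\label{wkb}
\begin{aligned}
&\partial_s\phi+|\nabla\phi|^2=0,\qquad\phi\big|_{s=0}=S_0,\\
&\partial_sb+2\nabla\phi\cdot\nabla b+b\Delta\phi
=\frac i\mu\big(\Delta b-F(b)\big).
\end{aligned}
\end{equation}
The phase is smooth as long as the maps $X_s(x)=\exp_x(2s\nabla S_0(x))$
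are diffeomorphisms. This holds for $0\le s\le\delta/(2L)$ if $\delta$
is small in terms of $\|W\|_{C^2}$ and $L$ is large, since
\[
X_{\delta/(2L)}(x)=\exp_x\big(-\nu\delta\nabla W+\delta L^{-1}\nabla S\big).
\]

The operator $i\Delta$ is skew-adjoint in every $H^m$. So for large
$\mu$, energy estimates show that $b$ exists on this interval and is
bounded in $C^\infty$. Suppose that $b=O(\mu^{-j})$ in
$C^\infty_{\rm loc}$ outside $X_s(K)$. Then the right-hand side of the
second equation in \eqref{wkb} is $O(\mu^{-j-1})$ there, and integration
along the rays gives the same bound for $b$. By induction, the solution
belongs to $\mathcal W(X_s(K))$.

Since $L$ is arbitrarily large, the map
$x\mapsto\exp_x(-\nu\delta\nabla W)$ lies in $\mathcal S$. The lemma
follows from the convergence of Euler's scheme.
\end{proof}

Next we obtain flows which can be run in both directions. They arise as
the drift in a rapidly moving grating.

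\begin{lemma}\label{lem:drift}
Let $x_0=\gamma_{z_0}(s_0)$ be an interior point of a chord. There is a
smooth vector field $Y$ on $M$, with $Y(x_0)\ne0$ orthogonal to the
chord, whose flow belongs to $\mathcal S$ for all positive and negative
times.
\end{lemma}

\begin{proof}
For each $s$, the parameters $z$ of the geodesics through
$\gamma_{z_0}(s)$ form a regular curve $C_s\subset\Sigma$ through $z_0$.
Its tangent line corresponds to the normal Jacobi fields vanishing at
$s$. This line coincides with that of $C_{s_0}$ for finitely many $s$
only, namely $s_0$ and the parameters conjugate to it.

Choose a real function $\alpha$ on $\Sigma$ such that $d\alpha(z_0)$ is
nonzero and annihilates the tangent line of $C_{s_0}$. Then $z_0$ is a
critical point of $\alpha|_{C_s}$ exactly for these finitely many $s$.
After adding a large multiple of $|z-z_0|^2$ to $\alpha$, all these
critical points are nondegenerate.

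Take $a\ge0$, supported close to $z_0$, with $a(z_0)>0$. By \eqref{W},
$W[ae^{i\kappa\alpha}](x)$ is an oscillatory integral over the unit
circle at $x$. One-dimensional stationary phase gives, as
$\kappa\to\infty$,
\begin{equation}\label{sp}
W[ae^{i\kappa\alpha}]=\kappa^{-1/2}e^{i\kappa\varphi}
\big(b+O_{C^\infty}(\kappa^{-1})\big).
\end{equation}
Here $b$ is supported in small discs around $x_0$ and its conjugate
points, and $b(x_0)\ne0$. The discs are disjoint because the chord is
injective. The real phase $\varphi$ is the critical value, extended
smoothly to $M$. As a function on the unit tangent bundle, $\alpha$ is
constant along geodesics and has nonzero differential. Hence
$\nabla\varphi(x_0)$ is nonzero and orthogonal to the chord.

We apply Lemma~\ref{lem:grad} to
\[
a_t=\kappa^{-1/4}a\,\big(1+\cos(\kappa\alpha+\Omega t)\big)\ge0,
\qquad\Omega=\pm\kappa^{3/2}.
\]
Along a trajectory, set $\theta=\kappa\varphi(x)+\Omega t$ and
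$b(x)e^{i\theta}=A+iB$. By \eqref{sp},
\[
\dot x=\nu\kappa^{1/4}B\nabla\varphi+O(\kappa^{-1/4}),\qquad
1=\frac{\dot\theta}\Omega\mp\nu\kappa^{-1/4}B|\nabla\varphi|^2
+O(\kappa^{-3/4}).
\]
Let $\Psi\in C^\infty(M)$, and multiply the leading term of
$\frac d{dt}\Psi(x)$ by the second identity. Since
$B\dot\theta=-\dot A+O(\kappa^{1/4})$, an integration by parts shows
that the term containing $\dot\theta/\Omega$ has time integral
$O(\kappa^{-1})$. On bounded time intervals we get
\[
\Psi(x(t))-\Psi(x(0))=\mp\int_0^tB^2|\nabla\varphi|^2\,
\nabla\varphi\cdot\nabla\Psi\,dt'+O(\kappa^{-1/4}).
\]
Now $B^2=\frac12|b|^2-\frac12\re(b^2e^{2i\theta})$, and by the same
integration by parts the second term contributes $O(\kappa^{-1/4})$.
Take for $\Psi$ the coordinates of an embedding of $M$. By Gronwall's
lemma, the flow converges uniformly to that of $\mp Y$, where
$Y=\frac12|b|^2|\nabla\varphi|^2\nabla\varphi$.
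\end{proof}

\begin{proposition}\label{prop:approx}
Let Assumption~\ref{ass} hold. For all $u_0\in C^\infty(M)$, $k\ge2$ and
$\eta>0$, there is a control of duration at most $\eta$ leading from
$u_0$ to a state of $H^k$ norm at most $\eta$.
\end{proposition}

\begin{proof}
The flows of Lemma~\ref{lem:drift}, for all chords, generate a group
$\mathcal G\subset\mathcal S$ of diffeomorphisms. The directions of the
chords through a given point form a nonempty open set, so the fields $Y$
span each tangent plane. The orbits of $\mathcal G$ are therefore open.
As $M$ is connected, $\mathcal G$ acts transitively.

Let $\varrho\in C_c^\infty(\omega)$ be equal to $1$ on a nonempty open
set $V$. By compactness, $M$ is covered by sets $V_j=X_j^{-1}(V)$,
$1\le j\le n$, with $X_j\in\mathcal G$. Apply successively $X_j$,
multiplication by $1-\varrho$, and $X_j^{-1}$. This shows that
$K\rightsquigarrow K'$ for every compact neighborhood $K'$ of
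$K\setminus V_j$. By induction on $j$, we have $M\rightsquigarrow K'$
for every compact neighborhood $K'$ of
$M\setminus(V_1\cup\dots\cup V_j)$. Thus $M\rightsquigarrow\emptyset$.

The constant family $u_0$ lies in $\mathcal W(M)$, and families in
$\mathcal W(\emptyset)$ tend to zero in $C^\infty$. It remains to take
$\mu$ large.
\end{proof}

\section{Exact control of small data}\label{sec:small}

No inverse function theorem is available here, since the linearization at
zero need not be controllable. We prove the following directly.

\begin{proposition}\label{prop:local}
Let Assumption~\ref{ass} hold. There is an integer $k\ge2$ such that,
for each $T>0$, every $u_0\in C^\infty(M)$ with sufficiently small $H^k$
norm can be steered exactly to zero by a control of duration $T$.
\end{proposition}

We use the time $s=t/h$, set $U(s)=e^{ish\Delta}$, and localize in the
variables $(s,x)$, with dual variables $(\sigma,\xi)$. The symbol of
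$-h^2P$ is $\sigma+|\xi|^2$, and a \emph{ray} is one of its null
bicharacteristics. We write $v=\OO(\e)$ if
\[
\|\partial_t^jv\|_{H^m}\le C_{j,m}\,\e\,h^{-C-m-2j}
\qquad\text{for all }j,m\ge0,
\]
with $C$ independent of $j$ and $m$. All constants, including those of
negligible terms, are uniform in the amplitude parameters
$\e,p,b\in(0,1]$ used below. Finally, $\equiv$ denotes equality up to a
control and a negligible term.

\subsection{Four-wave mixing}

Two fast waves sent from $\omega$ convert a third wave, localized near
$(x,\xi_3)$, into a prescribed one, localized near $(x,\xi)$.

\begin{lemma}\label{lem:mix}
Let $(x,\xi)\in T^*M$. There are $D_0>0$ and a nonzero
$\xi_3\in T_x^*M$ with the following properties. If $\xi\ne0$, the ray
through $(x,\xi_3)$ at $s=0$ passes over $\omega$ at some time $s<-D_0$
and at some time $s>D_0$.

For $g=\OO(1)$ localized sufficiently near $(x,\xi)$ and for
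$0<b\le p\le1$, there are $g_\pm=\OO(1)$ localized near $(x,\xi_3)$, and
$w=\OO(p)$, such that
\begin{gather*}
w=bU(s)g_-\quad(s\le-D_0),\qquad
w=U(s)(bg_++p^2bg)\quad(s\ge D_0),\\
Pw-F(w)\equiv\OO(p^{13}+p^4b+pb^2).
\end{gather*}
The control is $\OO(p)$ and is supported in $|s|<D_0$.
\end{lemma}

\begin{proof}
\emph{Step 1: the rays.} Take a unit vector $e$ such that
$t\mapsto\exp_x(te)$, $t\in[t_-,t_+]$, is a chord, with $t_-<0<t_+$. If
$\xi\ne0$, we may assume that $e$ is neither parallel nor orthogonal to
$\xi$, and we put $\xi_3=(\xi\cdot e)e$. If $\xi=0$, let $\xi_3$ be a
unit vector orthogonal to $e$. For a large constant $L$, set
\[
\xi_1=\xi+Le,\qquad\xi_2=\xi_3+Le.
\]
Then $\xi_1,\xi_2,\xi_3,\xi$ are the consecutive vertices of a
nondegenerate rectangle.

Let ray $j$ pass through $(x,\xi_j)$ at $s=0$, and let
$J=[t_-/(2L),t_+/(2L)]$. For large $L$, rays 1 and 2 follow the chord
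closely and lie over $\omega$ near both ends of $J$. During $J$ they
cross a fixed small ball around $x$ only once, along different
diameters, while ray 3 stays in that ball. So for $s$ near $J$, the
three rays are at a common point of $M$ only when $s=0$. Two of them may
meet at other times, necessarily with different covectors. We take
$D_0=O(1/L)$ with $J\subset(-D_0,D_0)$. The first assertion follows,
since for $\xi\ne0$ ray 3 runs along the chord at a speed independent of
$L$.

\emph{Step 2: a solvability rule.} Let $G=\OO(1)$ be supported in time
near $J$. Suppose that $G$ is localized near ray 1, or near ray 2, or
away from $\{\sigma+|\xi|^2=0\}$. Then $Py\equiv G$ has a solution
$y=\OO(1)$ with the same support and localization properties. In the
last case we use an elliptic parametrix. In the first two cases we take
the Duhamel integral
\begin{equation}\label{duh}
-ih\int_{-\infty}^sU(s-s')G(s')\,ds'
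\end{equation}
and cut it off in time just after the support of $G$. At that moment it
is localized over $\omega$, so the cutoff produces a control and a
negligible term.

\emph{Step 3: the fast waves.} Choose real $\phi_1,\phi_2$ with
$d\phi_j(x)=\xi_j$, and with Hessians at $x$ equal to the identity for
$j=1$ and to zero for $j=2$. Let $\beta$ be supported close to $x$, with
$\beta(x)=1$. Put
\[
\zeta_j=\theta(s)U(s)\big(\beta e^{i\phi_j/h}\big),\qquad
\zeta=\zeta_1+\zeta_2,
\]
where $\theta=1$ on $J$ and $\theta$ is supported near $J$. Then
$P\zeta\equiv0$.

We construct $Z=p\zeta+p^3Z_3+\dots+p^{11}Z_{11}$ such that
$PZ-F(Z)\equiv\OO(p^{13})$. Let $\Lambda_1$ be ray 1 and $\Lambda_0$ be
ray 2. For the other integers $n$, let $\Lambda_n$ consist of the
space-time covectors $n\rho_1+(1-n)\rho_2$ at the meeting points of
these two rays, where $\rho_j=(-|\eta_j|^2,\eta_j)$ is the covector of
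ray $j$. On such a $\Lambda_n$, the symbol of $-h^2P$ equals
\[
n(n-1)|\eta_1-\eta_2|^2\ne0 .
\]
If $v,v',v''$ are localized near $\Lambda_n,\Lambda_{n'},\Lambda_{n''}$,
then $v\overline{v'}v''$ is localized near $\Lambda_{n-n'+n''}$. So, by
induction, the source term for each $Z_j$ is a finite sum of terms
covered by Step 2.

\emph{Step 4: the third wave.} Let $\zeta_3=U(s)g_-$ and
$w=Z+b\zeta_3+p^2by$, with $g_-$ and $y$ of size $\OO(1)$. Then
\[
F(w)=F(Z)+\nu p^2b\big(2|\zeta|^2\zeta_3+\zeta^2\overline\zeta_3\big)
+\OO(p^4b+pb^2).
\]
We must solve
$Py\equiv\nu(2|\zeta|^2\zeta_3+\zeta^2\overline\zeta_3)$. Where rays
$i,j,l$ meet with covectors $\eta_i,\eta_j,\eta_l$, the product
$\zeta_i\overline\zeta_j\zeta_l$ is localized near a covector at which
the symbol equals $2(\eta_i-\eta_j)\cdot(\eta_l-\eta_j)$. By Step 1,
this number is nonzero for
\[
\zeta_1^2\overline\zeta_3,\qquad\zeta_2^2\overline\zeta_3,\qquad
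\zeta_1\zeta_2\overline\zeta_3,\qquad\overline\zeta_1\zeta_2\zeta_3 ,
\]
and Step 2 applies to these four terms.

For the remaining terms we use \eqref{duh} without cutoff. The source
$2\nu(|\zeta_1|^2+|\zeta_2|^2)\zeta_3$ is localized near ray 3, and its
contribution for $s\ge D_0$ defines $g_+-g_-$. The source
$2\nu\zeta_1\overline\zeta_2\zeta_3$ contributes
$-2i\nu hU(s)\mathcal Tg_-$ to $y$ for $s\ge D_0$, where
\begin{equation}\label{T}
\mathcal T=\int U(-s)\,\zeta_1\overline\zeta_2\,U(s)\,ds .
\end{equation}
We show in Appendix~\ref{sec:app} that $h^{-1/2}\mathcal T$ is an
elliptic Fourier integral operator of order zero, from a neighborhood of
$(x,\xi_3)$ to a neighborhood of $(x,\xi)$. Its microlocal inverse gives
$g_-=\OO(1)$, localized near $(x,\xi_3)$, such that
$-2i\nu h\mathcal Tg_--g$ is negligible. A negligible modification of
$y$ completes the proof.
\end{proof}

\begin{lemma}\label{lem:insert}
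Every $(x,\xi)\in T^*M$ has a neighborhood $\mathcal V$ and a constant
$D$ with the following property. For $g=\OO(1)$ localized in
$\mathcal V$ and $0<\e\le1$, there is $w=\OO(\e^{1/10})$ such that
\[
w=0\quad(s\le-D),\qquad w=\e U(s)g\quad(s\ge D),\qquad
Pw-F(w)\equiv\OO(\e^{11/10}).
\]
The control is $\OO(\e^{1/10})$ and is supported in $|s|<D$. If
$\xi\ne0$, the exponents $1/10$ and $11/10$ may be replaced by $1/5$ and
$7/5$.
\end{lemma}

\begin{proof}
Let $\xi\ne0$. Apply Lemma~\ref{lem:mix} with $p=\e^{1/5}$ and
$b=\e^{3/5}$. Switch on $bU(s)g_-$ before $-D_0$, and switch off
$bU(s)g_+$ after $D_0$, at times when ray 3 lies over $\omega$. The
residual is $\OO(p^{13}+p^4b+pb^2)=\OO(\e^{7/5})$.

Let $\xi=0$. Apply Lemma~\ref{lem:mix} with $p=\e^{1/10}$ and
$b=\e^{4/5}$, which gives the residual $\OO(\e^{6/5})$. Ray 3 may now
avoid $\omega$, but it carries unit covectors. By the first case and
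compactness, the lemma holds at all unit covectors with a common
constant $D_1$. Use it around the time $-D_0-D_1$ to create
$bU(s)g_-$, and around the time $D_0+D_1$ to add $-bU(s)g_+$. These two
operations involve functions of size $\OO(b^{1/5})$. Their residuals,
and their interactions with the waves of size $\OO(b)$ already present,
are $\OO(b^{7/5})=\OO(\e^{28/25})$.
\end{proof}

\subsection{Reduction of the norm}

Fix $\psi\in C_c^\infty(\R)$ equal to $1$ on $[-1,1]$, and let
$\Pi_h=\psi(h^2\Delta)$.

\begin{lemma}\label{lem:step}
There is $N_0\ge1$ such that for each $N\ge N_0$ there is $h(N)>0$ with
the following property. Let $h\le h(N)$, and let $u_0\in C^\infty(M)$
satisfy
\begin{equation}\label{hyp}
\|u_0\|_{L^2}\le h^N,\qquad\|(1-\Pi_h)u_0\|_{H^2}\le h^{N+1}.
\end{equation}
Then there is a control $f$ of duration $h^{1/2}$ such that $|u|\le1$
and
\[
\|u(h^{1/2})\|_{L^2}\le h^{N+1/5},\qquad
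\|\partial_t^jf\|_{H^m}\le C_{j,m}h^{N/20-m-2j}.
\]
The constants $C_{j,m}$ do not depend on $N$, $h$ or $u_0$, and $f$ is
supported over a fixed compact subset of $\omega$.
\end{lemma}

\begin{proof}
Up to a negligible operator, write $\Pi_h=A_1+\dots+A_I$, where each
$A_i$ is microsupported in one of the neighborhoods of
Lemma~\ref{lem:insert}. Let $D$ be the largest of the associated
constants. The interval $(0,h^{1/2})$ contains $n\simeq h^{-1/2}$
disjoint windows $|t-t_l|\le Dh$.

We use one operator $A_i$ in each window, chosen by Maurey's sampling
argument \cite{Pi}. Let $i_1,\dots,i_n$ be independent and uniform in
$\{1,\dots,I\}$, and put
\[
g_l=-\frac InA_{i_l}e^{it_l\Delta}u_0 .
\]
The sum $\sum_le^{-it_l\Delta}g_l$ has mean $-\Pi_hu_0$, up to a
negligible term, and its variance in $L^2$ is $O(\|u_0\|_{L^2}^2/n)$. So
we can fix the indices in such a way that
\begin{equation}\label{sample}
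\Big\|u_0+\sum_le^{-it_l\Delta}g_l\Big\|_{L^2}\lesssim h^{N+1/4}.
\end{equation}

In the $l$-th window, apply Lemma~\ref{lem:insert} with $\e=h^N$ and
$g=g_l/\e$. These functions $g$ lie in the image of a fixed ball of
$L^2$ under one of the $A_i$, so all estimates are uniform. We obtain
functions $w_l$ which vanish before their window and equal
$e^{i(t-t_l)\Delta}g_l$ after it. Set
$u_{\rm app}=e^{it\Delta}u_0+\sum_lw_l$.

At each time at most one $w_l$ is inside its window. The sum of the
other terms is $O(h^{N-C})$ in $H^2$. Hence, with $C$ independent of
$N$,
\[
\|u_{\rm app}\|_{H^2}\lesssim h^{N/10-C},\qquad
\|Pu_{\rm app}-F(u_{\rm app})-f\|_{H^2}\lesssim h^{11N/10-C}+O(h^\infty),
\]
for a control $f=\OO(h^{N/10})$. If $N_0$ is large and $h\le h(N)$, then
$f$ obeys the stated bounds, $u_{\rm app}$ is small in $H^2$, and the
residual is at most $h^{N+1}$. The $H^2$ energy estimate gives
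$u-u_{\rm app}=O(h^{N+1})$, and we conclude by \eqref{sample}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:local}]
As in the method of Lebeau and Robbiano \cite{LR}, we work on successive
time intervals with increasing frequency cutoffs. We apply
Lemma~\ref{lem:step} with parameters $(h_n,N_n)$, $n\ge0$, where
\[
h_{n+1}=h_n^{1+1/(20N_n)},\qquad N_{n+1}\in\{N_n,N_n+1/10\}.
\]
Since $N_n\le N_0+n/10$, we have $h_n\le h_0^{c\sqrt{n+1}}$ for some
$c>0$. We fix $h_0$ so small that the total time $T_*=\sum h_n^{1/2}$ is
less than $\min(1,T)$, whatever the choice of the $N_n$.

Let $u^{(n)}$ be the state at the start of step $n$, and suppose that
steps $0,\dots,n$ have been carried out. Then
\[
\|u^{(n+1)}\|_{L^2}\le h_n^{N_n+1/5}\le h_{n+1}^{N_n+1/10}.
\]
Since $|u|\le1$ throughout, \eqref{tame} applied from time $0$ gives
$\|u^{(n+1)}\|_{H^m}\le C_m(1+\|u_0\|_{H^m})h_n^{-m}$. Therefore
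\[
\|(1-\Pi_{h_{n+1}})u^{(n+1)}\|_{H^2}
\le C_m'(1+\|u_0\|_{H^m})\,h_{n+1}^{m/(20N_n+1)-2}.
\]
Take $m=m(N_n)$, where $m(N)=\lceil(20N+1)(N+5)\rceil$. The right-hand
side is at most $h_{n+1}^{N_n+2}$ provided that $h_n\le H(N_n)$. Here
$H(N)\in(0,h(N)]$ depends only on $N$ and on an upper bound for
$\|u_0\|_{H^{m(N)}}$. In that case \eqref{hyp} holds at step $n+1$ for
both choices of $N_{n+1}$.

We choose $N_{n+1}=N_n+1/10$ if $h_{n+1}\le H(N_n+1/10)$, and
$N_{n+1}=N_n$ otherwise. This preserves the condition $h_n\le H(N_n)$.
Since $h_n\to0$, it also forces $N_n\to\infty$. To start the induction,
set $k=m(N_0)$, assume $\|u_0\|_{H^k}\le1$, and decrease $h_0$ so that
$h_0\le H(N_0)$. Then \eqref{hyp} holds for $(h_0,N_0)$ as soon as
$\|u_0\|_{H^k}$ is small enough.

Because $N_n\to\infty$, every derivative of the concatenated control
tends to zero as $t\to T_*$. Its extension by zero thus belongs to
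$C_c^\infty((0,T)\times\omega)$. By \eqref{tame}, the solution is smooth
up to $T_*$. It vanishes at $T_*$, and hence on $[T_*,T]$.
\end{proof}

\section{Conclusion and further remarks}\label{sec:disc}

\subsection{Proof of Theorem~\ref{theo}}
Let $k$ be given by Proposition~\ref{prop:local}. By
Proposition~\ref{prop:approx}, we can make the solution as small as we
wish in $H^k$ before time $T/4$. By Proposition~\ref{prop:local}, we can
then reach zero at time $T/2$. The same applies to the datum
$\overline u_1$. If $u$ solves \eqref{nls} with source $f$, then
$\overline u(T-t)$ solves it with source $\overline f(T-t)$. This gives
a trajectory from $0$ to $u_1$ on $[T/2,T]$. Both pieces vanish near
$t=T/2$, so they join smoothly. \qed

\subsection{Other geometries}
Assumption~\ref{ass} holds whenever each point lies on a simple closed
geodesic meeting $\omega$. This covers every nonempty open subset of the
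round projective plane or of a flat torus. It also covers every sphere
of revolution, as soon as $\omega$ contains a pole: one uses the
meridians. Such a surface may have any finite number of stable closed
geodesics far from $\omega$. For fixed $\omega$, the assumption persists
under small smooth perturbations of the metric, by compactness.

\subsection{Scope of the result}
We have not proved Theorem~\ref{theo} for all pairs $(M,\omega)$. If a
geodesic crosses itself at a right angle, the two branches of the beam
resonate with the harmonic $n=0$, and the proof of
Proposition~\ref{prop:DA} breaks down. The theorem is also confined to
smooth states, since the corrections in Lemma~\ref{lem:insert} are much
larger than the errors they remove. Finally, the proof gives no useful
bound on the cost of the control for large data.

\appendix
\section{Ellipticity of the mixing operator}\label{sec:app}

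We study the operator $\mathcal T$ of \eqref{T} on functions localized
near $(x,\xi_3)$. By Step 1 in the proof of Lemma~\ref{lem:mix}, only
small $|s|$ contribute, up to a negligible error. For such $s$, the WKB
method gives $\zeta_1\overline\zeta_2=Be^{i\Phi/h}$ up to a negligible
term. Here $B$ is a symbol with $B(0,x)=1$, $\Phi=\phi_1-\phi_2$, and
$\partial_s\phi_j+|d\phi_j|^2=0$. We extend $\Phi$ smoothly to $M$.

The operators $E_s=U(-s)e^{i\Phi/h}U(s)$ satisfy
$-ih\partial_sE_s=E_sQ_s$, with
\[
Q_s=U(-s)\big(\partial_s\Phi-e^{-i\Phi/h}h^2\Delta e^{i\Phi/h}
+h^2\Delta\big)U(s).
\]
By Egorov's theorem, the principal symbol $q(s,y,\eta)$ of $Q_s$ is the
pull-back, by the flow of $|\eta|^2$ at time $s$, of
\begin{equation}\label{res}
\partial_s\Phi+|\eta+d\Phi|^2-|\eta|^2
=2(d\phi_1-d\phi_2)\cdot(\eta-d\phi_2).
\end{equation}
The integrand in \eqref{T} is $E_s$ composed with the pseudodifferential
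operator $U(-s)BU(s)$. By the short-time parametrix
\cite[Chapter~10]{Zw}, the kernel of $\mathcal T$ is thus, in local
coordinates,
\[
(2\pi h)^{-2}\iint e^{i(\Theta(s,y,\eta)-y'\cdot\eta)/h}
\widetilde B(s,y,\eta;h)\,d\eta\,ds .
\]
The symbol $\widetilde B$ is elliptic at $(0,x,\xi_3)$, and
\[
\partial_s\Theta=q(s,\partial_\eta\Theta,\eta),\qquad
\Theta(0,y,\eta)=y\cdot\eta+\Phi(0,y).
\]

At $(0,x,\xi_3)$ we have $\Theta_s=0$, by \eqref{res} and the right
angle at $\xi_2$. Also $\Theta_\eta=x$ and
$\Theta_y=\xi_3+\xi_1-\xi_2=\xi$. Differentiating the equation for
$\Theta$, we find at this point
\[
\det\begin{pmatrix}\Theta_{y\eta}&\Theta_{ys}\\
\Theta_{s\eta}&\Theta_{ss}\end{pmatrix}
=\det\begin{pmatrix}\mathrm{Id}&q_y\\
q_\eta^{\,T}&q_s+q_y\cdot q_\eta\end{pmatrix}=q_s .
\]
The number $q_s$ is the derivative of \eqref{res} along ray 3. The
covariant derivative of $\nabla\phi_j$ along this ray, at $s=0$, is
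$2\nabla^2\phi_j\,(\xi_3-\xi_j)$. With our choice of Hessians,
\[
q_s=4(\xi_3-\xi_1)\cdot(\xi_3-\xi_2)=4L^2\ne0 .
\]

The nonvanishing of this determinant is exactly the condition for the
phase, with fiber variables $(\eta,s)$, to be nondegenerate and to
parametrize a local canonical graph \cite[Section~4.1]{HoF}. The
canonical transformation sends $(x,\xi_3)$ to $(x,\xi)$. With three
fiber variables, an operator of order zero carries the factor
$h^{-5/2}$. So $h^{-1/2}\mathcal T$ is elliptic of order zero, and it
has a microlocal inverse modulo $O(h^\infty)$ associated with the
inverse transformation.

\end{document}
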